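\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The Sharp Arithmetic Threshold for Fourier Decay]{The Sharp Arithmetic Threshold for Fourier Decay of Quasiperiodic Spectral Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

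\begin{document}

\begin{abstract}
We determine the arithmetic range in which the spectral measures of the subcritical almost Mathieu operator have square-root behavior. If $\lambda<e^{-2\beta(\alpha)}$, then at every phase a set $X$ has spectral mass $O(|X|^{1/2})$, and the return amplitude is asymptotically $t^{-1/2}$ times an explicit almost periodic function. If $\lambda>e^{-2\beta(\alpha)}$, every power law fails at every phase. At equality both behaviors occur. The positive part holds for analytic potentials on any energy interval that is subcritical in a strip of half-width $h>\beta(\alpha)/\pi$. This removes the Diophantine and global subcriticality hypotheses from the bounds of Wang and Zhou \cite{WZ}. We also show that $|\log\lambda|=2\beta(\alpha)$ is the threshold for H\"older continuity of the integrated density of states and for homogeneity of the spectrum.

The main step is an estimate of the Lyapunov exponent in the spectral gaps, which is proved without almost reducibility or localization.
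\end{abstract}

\maketitle

\section{Introduction}

The return amplitude of a quantum state is the Fourier transform of its spectral measure, so its decay reflects the singularities of that measure. For a periodic Schr\"odinger operator these are finitely many inverse square roots, and the decay rate is $t^{-1/2}$. A subcritical quasiperiodic operator typically has infinitely many spectral edges, and their mutual distances depend on how well the frequency is approximated by rationals. In this paper we find how much rational approximation the periodic picture can tolerate.

\subsection{Quasiperiodic operators and main results}

Let $v$ be real analytic on $\T=\R/\Z$, let $\alpha$ be irrational, and let
$$
(H_{\alpha,\theta}\psi)_n=\psi_{n+1}+\psi_{n-1}+v(\theta+n\alpha)\psi_n
$$
act on $\ell^2(\Z)$. The choice $v(\theta)=2\lambda\cos2\pi\theta$, $\lambda>0$, gives the almost Mathieu operator (AMO). We write $\Sigma=\Sigma_\alpha$ for the spectrum, $N$ for the integrated density of states, and $\mu_{\theta,f}$ for the spectral measure of $f$. We put $\mu_\theta=\mu_{\theta,\delta_0}$. Since $\mu_{\theta,\delta_n}=\mu_{\theta+n\alpha}$, a statement for all phases covers all sites. For a finite measure $\mu$, let
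$$
\widehat\mu(t)=\int e^{-itx}\,d\mu(x),\qquad F_\mu(z)=\int\frac{d\mu(x)}{x-z}.
$$
Let $L(E;y)$ be the Lyapunov exponent of the cocycle $(\alpha,A_E(\cdot+iy))$, where
$$
A_E(\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},
$$
and let $L(E)=L(E;0)$. An energy $E\in\Sigma$ is \emph{subcritical} if $L(E;y)=0$ for small $|y|$. For AMO with $\lambda<1$, Avila \cite{AvilaGlobal} proved that
\begin{equation}\label{eq:amo-strip}
L(E;y)=0\qquad\text{for } E\in\Sigma,\quad |y|<\tfrac1{2\pi}\log\lambda^{-1}.
\end{equation}
With $p_n/q_n$ the convergents of $\alpha$, set $\beta(\alpha)=\limsup_n q_n^{-1}\log q_{n+1}$.

Suppose that $\alpha$ is Diophantine and that all of $\Sigma$ is subcritical. Wang and Zhou \cite{WZ} proved that then $\mu_\theta(X)\le C|X|^{1/2}$ for all Borel sets $X$, as asked by Avila and Jitomirskaya \cite{AJ}, and that $|\widehat\mu_\theta(t)|\le C|t|^{-1/2}$. For these frequencies they also confirmed a conjecture of Aloisio, Carvalho, and de Oliveira, which originates in numerical work of Zhong and Mosseri \cite{ZM}.

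\begin{conjecture}[see {\cite[Conjecture~1.1]{WZ}}, and cf.\ \cite{ACO}]\label{conj}
For AMO with $0<\lambda<1$, the average $\frac1T\int_0^T|\widehat\mu_\theta(t)|^2dt$ is of order $(\log T)/T$ as $T\to\infty$.
\end{conjecture}

In the other direction, they deduced from \cite{ALSZ} that for $e^{-2\beta(\alpha)/3}<\lambda<1$ all power laws fail for $\mu_\theta+\mu_{\theta+\alpha}$ at a dense $G_\delta$ set of phases. Our first theorem gives the range of validity of these results and of Conjecture~\ref{conj}. It also sharpens the Fourier bound to an asymptotic formula.

Let $\cE$ be the set of \emph{edges}, that is, of endpoints of components of $\R\setminus\Sigma$. For $E\in\cE$, put $\sigma_E=1$ if the component lies to the right of $E$, and $\sigma_E=-1$ otherwise.

\begin{theorem}\label{thm:amo}
Consider AMO with $0<\lambda<1$.

{\rm(i)} Let $\lambda<e^{-2\beta(\alpha)}$. There is $C<\infty$ such that, for all $\theta\in\T$, $f\in\ell^1(\Z)$, $t\in\R$ and Borel sets $X$,
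\begin{equation}\label{eq:bounds}
\mu_{\theta,f}(X)\le C\|f\|_{\ell^1}^2|X|^{1/2},\qquad |\widehat\mu_\theta(t)|\le C(1+|t|)^{-1/2}.
\end{equation}
There are $\rho_E(\theta)\ge0$, with $\sum_E\sup_\theta\rho_E(\theta)<\infty$ and $\inf_\theta\sum_E\rho_E(\theta)^2>0$, such that for every $\theta$
\begin{gather}
\widehat\mu_\theta(t)=\frac1{\sqrt{\pi t}}\sum_{E\in\cE}\rho_E(\theta)e^{-itE+i\sigma_E\pi/4}+o(t^{-1/2}),\qquad t\to+\infty,\label{eq:asym}\\
\lim_{T\to\infty}\frac1{\log T}\int_0^T|\widehat\mu_\theta(t)|^2dt=\frac1\pi\sum_{E\in\cE}\rho_E(\theta)^2.\label{eq:avg}
\end{gather}

{\rm(ii)} Let $\lambda>e^{-2\beta(\alpha)}$. For every $\theta\in\T$ and $s>0$, with $I$ ranging over intervals,
\begin{equation}\label{eq:fail}
\sup_{0<|I|\le1}\frac{\mu_\theta(I)}{|I|^s}=\limsup_{t\to\infty}t^s|\widehat\mu_\theta(t)|=\limsup_{T\to\infty}T^{s-1}\int_0^T|\widehat\mu_\theta(t)|^2dt=\infty.
\end{equation}

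{\rm(iii)} For each $\lambda$ there are two frequencies with $\lambda=e^{-2\beta(\alpha)}$, one satisfying the conclusions of {\rm(i)} and the other those of {\rm(ii)}.
\end{theorem}

Thus $\beta(\alpha)$ does not decide the case of equality. We do not give a finer arithmetic criterion for that case. Part (i) is a special case of the following theorem, which is local in the energy.

\begin{theorem}\label{thm:general}
Let $v$ be holomorphic for $|\Im\theta|<h$, and let $I$ be an open interval. Assume that
\begin{equation}\label{eq:hyp}
\beta(\alpha)<\pi h,\qquad L(E;y)=0\quad\text{for }E\in\Sigma\cap I,\ |y|<h.
\end{equation}
Then $\rho_E(\theta)=\lim_{y\downarrow0}\sqrt y\,|F_{\mu_\theta}(E+iy)|$ exists for $E\in\cE\cap I$. For compact $K\subset I$, one has $\sum_{E\in\cE\cap K}\sup_\theta\rho_E(\theta)<\infty$ and
$$
\mu_{\theta,f}(X)\le C_K\|f\|_{\ell^1}^2|X|^{1/2},\qquad \theta\in\T,\quad X\subset K.
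$$
For $\chi\in C_c^\infty(I)$ and every $\theta$, one has $|\widehat{\chi\mu_\theta}(t)|\le C_\chi(1+|t|)^{-1/2}$ and
$$
\widehat{\chi\mu_\theta}(t)=\frac1{\sqrt{\pi t}}\sum_{E\in\cE\cap I}\chi(E)\rho_E(\theta)e^{-itE+i\sigma_E\pi/4}+o(t^{-1/2}),\qquad t\to+\infty.
$$
If $\Sigma\subset I$, all conclusions of Theorem~\ref{thm:amo}{\rm(i)} hold.
\end{theorem}

Theorem~\ref{thm:amo} shows that $\beta(\alpha)<\pi h$ cannot be weakened, even to $\beta(\alpha)\le\pi h$. If $\beta(\alpha)=0$, then \eqref{eq:hyp} holds near every subcritical energy, by the stability of subcriticality \cite{AvilaGlobal}. For $\beta(\alpha)>0$, the closest earlier result is that of Liu and Yuan \cite{LiuYuan}. For AMO it gives the first bound in \eqref{eq:bounds} for intervals, when $\lambda<e^{-C\beta(\alpha)}$ with a large constant $C$.

The same threshold governs the integrated density of states and the geometry of the spectrum. A compact set $S$ is \emph{homogeneous} if there is $c>0$ such that $|S\cap(x-r,x+r)|\ge cr$ for all $x\in S$ and $0<r<c$.

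\begin{corollary}\label{cor:ids}
Consider AMO with $\lambda\ne1$. If $|\log\lambda|>2\beta(\alpha)$, then $N$ is $1/2$-H\"older continuous and $\Sigma$ is homogeneous. If $|\log\lambda|<2\beta(\alpha)$, then $N$ is not H\"older continuous with any exponent and $\Sigma$ is not homogeneous.
\end{corollary}

Han and Schlag \cite{HS} proved H\"older continuity under a condition which for AMO reads $|\log\lambda|>4\beta(\alpha)$. Homogeneity was known when $\beta(\alpha)$ is small compared with $|\log\lambda|$ \cite{LYZZ,LiuShi}. Avila, Last, Shamis, and Zhou \cite{ALSZ} showed that both properties fail for $|\log\lambda|<2\beta(\alpha)/3$. The value $2\beta(\alpha)$ is also the localization threshold at completely resonant phases, found by Liu \cite{Liu1,Liu2}. These phases are dual to the gap edges, but our proofs do not use this connection.

\subsection{Heights of the spectral gaps}

Let $G_k$, $k\ne0$, be the gap on which $N\equiv k\alpha\pmod\Z$, if it is open, and let $G_0$ be the union of the two unbounded gaps. For $k\neq0$ put
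$$
\gamma_k=|G_k|,\qquad L_k=\sup_{G_k}L,\qquad \epsilon_k=\min_{0<m\le2|k|}\|m\alpha\|_{\R/\Z}.
$$
The $dN$-mass between $G_k$ and any other $G_l$ with $|l|\le|k|$ is at least $\epsilon_k$. We show that the height $L_k$ is exponentially small on this scale.

\begin{theorem}\label{thm:gaps}
Assume \eqref{eq:hyp}, and let $J\subset I$ be a compact interval. The bounded gaps $G_k\subset J$ satisfy
\begin{equation}\label{eq:gap-rate}
c\gamma_k\le L_k\le e^{-(2\pi h-2\beta(\alpha)-o(1))|k|},\qquad |k|\to\infty,
\end{equation}
and, for some $c,C>0$ and all $l\ne k$ with $|l|\le|k|$,
\begin{equation}\label{eq:gap-rel}
L_k\le Ce^{-c|k|}\epsilon_k,\qquad \gamma_k\le Ce^{-c|k|}\dist(G_k,G_l).
\end{equation}
\end{theorem}

Exponential decay of the gaps was proved by Leguil, You, Zhao, and Zhou \cite{LYZZ} for $\beta(\alpha)=0$, and by Liu and Shi \cite{LiuShi} when $h$ exceeds a large multiple of $\beta(\alpha)$. For AMO with Diophantine frequency, \eqref{eq:gap-rate} agrees with the exact rate found by Ge, You, and Zhou \cite{GYZ}.

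\subsection{Reflectionless measures and thickness}

Let $S$ be compact, with $b_0=\min S<a_0=\max S$. Let $\mathcal R(S)$ be the set of probability measures $\mu$ on $S$ with $\Re F_\mu(x+i0)=0$ for almost every $x\in S$. List the bounded gaps of $S$ in some order as $O_1,O_2,\dots$, and put $O_0=\R\setminus[b_0,a_0]$. Our geometric hypothesis is
\begin{equation}\label{eq:thick}
\sum_{j\ge1}\sqrt{\tau_j}<\infty,\qquad \tau_j=\frac{|O_j|}{\min_{0\le l<j}\dist(O_j,O_l)}.
\end{equation}
The numbers $1/\tau_j$ are the ratios that define Newhouse's thickness \cite{Newhouse}. We set $\tau_0=1$ and define $\cE$ and $\sigma_E$ for $S$ as above.

\begin{theorem}\label{thm:refl}
Assume \eqref{eq:thick}. Then $S$ is homogeneous. Uniformly in $\mu\in\mathcal R(S)$, one has $\mu(X)\le C|X|^{1/2}$ and $|\widehat\mu(t)|\le C(1+|t|)^{-1/2}$, and the limits $\rho_E=\lim_{y\downarrow0}\sqrt y\,|F_\mu(E+iy)|$ satisfy $\rho_E\le C\sqrt{\tau_j}$ for $E\in\partial O_j$. For every such $\mu$,
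\begin{equation}\label{eq:refl-asym}
\widehat\mu(t)=\frac1{\sqrt{\pi t}}\sum_{E\in\cE}\rho_Ee^{-itE+i\sigma_E\pi/4}+o(t^{-1/2}),\qquad t\to+\infty.
\end{equation}
\end{theorem}

The upper bounds follow from \cite{WZ} once \eqref{eq:thick} is shown to imply the Craig-type condition of that paper. Our contributions to Theorem~\ref{thm:refl} are this implication and formula \eqref{eq:refl-asym}.

\subsection{Difficulties and ideas of the proofs}

In \cite{WZ} the gaps are exponentially short and polynomially separated. When $\beta(\alpha)>0$ their separations can also be exponentially small, so we can afford no loss in the exponents.

For $E\in G_k$ we study the projection $\Pi(\theta)$ onto the stable direction of the cocycle. It winds $|k|$ times, which forces it to grow like $e^{2\pi|k||\Im\theta|}$. On the other hand, every horizontal circle contains a point where $\|\Pi\|\le C/L(E)$, and this bound spreads along orbits and then, by subharmonicity, to a smaller strip. The latter argument is due to Avila \cite{AvilaKAM}, who used it for $\beta(\alpha)=0$ in his proof of the Almost Reducibility Conjecture.

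We make Avila's argument sharp in two ways. A comparison with a periodic operator gives the a priori bound $\log\|\Pi\|\le q_{n+1}$ at the relevant scale. Carleman's method shows that $q_n$ orbit points reduce it by a factor of about $e^{-\pi q_n\delta}$ across a strip of width $\delta$. These two quantities balance at $\pi\delta=\beta(\alpha)$, which is the source of the threshold. This yields \eqref{eq:gap-rate}. A second application, to the $q_n$-step transfer matrix, gains the factor $\epsilon_k$ in \eqref{eq:gap-rel}.

Beyond the threshold we sample solutions at multiples of $q=q_n$. Near a band edge of the periodic approximant, the samples solve a Mathieu-type equation with amplitude $\lambda^q$ and step $\epsilon=q\alpha-p$. If $\epsilon^2\ll\lambda^q$, its barriers are almost impenetrable. Such barriers were exploited in \cite{LS,ALSZ}. The difficulty is that replacing $\alpha$ by $p/q$ causes an error of order $\epsilon$, which may be much larger than $\lambda^q$. We compute this term and show that it only shifts the energy. It corresponds to the Rammal--Wilkinson correction of semiclassical theory \cite{RB}.

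\section{Fourier asymptotics of reflectionless measures}

\subsection{From thickness to the Craig-type condition}

In this section we write $\gamma_j=|O_j|$ for $j\ge1$, $\gamma_0=a_0-b_0$, $\eta_{jl}=\dist(O_j,O_l)$, and
$$
\mathcal C_j=\prod_{l\ge0,\ l\ne j}\Big(1+\frac{\gamma_l}{\eta_{jl}}\Big)^{1/2}.
$$

\begin{theorem}[{Wang--Zhou \cite[Theorems 1.5 and 1.6, Corollary 2.1]{WZ}}]\label{thm:WZ}
Suppose that $|S|>0$ and $\sum_j\sqrt{\gamma_j}\,\mathcal C_j<\infty$. Then every $\mu\in\mathcal R(S)$ is absolutely continuous and
\begin{equation}\label{eq:pf}
F_\mu(z)^2=\sum_{E\in\cE}\frac{\sigma_E\rho_E^2}{z-E},\qquad \Im z>0,
\end{equation}
where $0\le\rho_E\le C\sqrt{\gamma_j}\,\mathcal C_j$ for $E\in\partial O_j$. Moreover $\mu(X)\le C|X|^{1/2}$ and $|\widehat\mu(t)|\le C(1+|t|)^{-1/2}$. The constant $C$ depends only on $S$.
\end{theorem}

\begin{lemma}\label{lem:craig}
If \eqref{eq:thick} holds, then $S$ is homogeneous and $\gamma_j\mathcal C_j^2\le C\tau_j$ for all $j\ge0$.
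\end{lemma}

\begin{proof}
Choose $m$ with $\sum_{l>m}\tau_l\le1/4$. Let $2r$ be less than $\gamma_0$ and than all $\eta_{jl}$ with $j<l\le m$. Given $x\in S$, let $O_j$ be the first gap meeting $(x-r,x+r)$, if there is one. It meets only one half of this interval. Every other gap $O_l$ meeting the interval has $l>m$ and $\gamma_l\le2r\tau_l$. Hence $S$ has measure at least $r/2$ in the other half.

For $l>j$ we have $\gamma_l/\eta_{jl}\le\tau_l$, so these factors of $\mathcal C_j^2$ have a bounded product. This settles $j=0$. For $0\le m<j$ put
$$
D_m=\min_{l\le m}\eta_{jl},\qquad P_m=D_m\prod_{l\le m}\Big(1+\frac{\gamma_l}{\eta_{jl}}\Big).
$$
Then $P_0\le2\gamma_0$. For $1\le m<j$, the triangle inequality and $\gamma_j\le\tau_j\eta_{jm}$ give
$$
\gamma_m\le\tau_m(\eta_{jm}+\gamma_j+D_{m-1})\le(2+\tau_j)\tau_m\max(\eta_{jm},D_{m-1}).
$$
Consequently
$$
\frac{P_m}{P_{m-1}}=\frac{\min(\eta_{jm},D_{m-1})}{D_{m-1}}\Big(1+\frac{\gamma_m}{\eta_{jm}}\Big)\le1+\frac{\gamma_m}{\max(\eta_{jm},D_{m-1})}\le1+C\tau_m.
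$$
So $P_{j-1}\le C$, and $\gamma_j\mathcal C_j^2\le C\gamma_j/D_{j-1}=C\tau_j$.
\end{proof}

\subsection{Pointwise asymptotics}

\begin{proof}[Proof of Theorem~\ref{thm:refl}]
By Lemma~\ref{lem:craig}, Theorem~\ref{thm:WZ} applies. Dominated convergence in \eqref{eq:pf} identifies $\rho_E$ with the stated limit. It remains to prove \eqref{eq:refl-asym}.

Write $F=F_\mu$ and $d\mu=w\,dx$. Since $\sum_E\rho_E|x-E|^{-1/2}$ is locally integrable, \eqref{eq:pf} holds for almost every boundary value. Put
$$
u_y=\pi^{-1}\Im F(\cdot+iy),\qquad g_y=y^{-1/2}(w-u_y),\qquad y=1/t.
$$
As $u_y$ is the Poisson integral of $w$,
\begin{equation}\label{eq:gy}
\int g_y=0,\qquad \widehat{g_y}(t)=(1-e^{-1})\sqrt t\,\widehat\mu(t).
\end{equation}
We use the one-sided comparison of \cite{WZ}. At almost every point where $w>u_y$, we have $F(x+i0)=i\pi w(x)$, and therefore
$$
\pi^2(w-u_y)^2\le\pi^2(w^2-u_y^2)\le\Re\big(F(x+iy)^2-F(x+i0)^2\big)\le\sum_E\frac{\rho_E^2\,y^2}{|x-E|\,((x-E)^2+y^2)}.
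$$
With $K(s)=|s|^{-1/2}(1+s^2)^{-1/2}$, this gives
\begin{equation}\label{eq:onesided}
\pi\,(g_y)_+(x)\le\sum_E\rho_E\,y^{-1}K\big((x-E)/y\big).
\end{equation}

Next we find the limit of $g_y$ near a fixed edge $E$. Let $F_0(\zeta)$ be a square root of $\sigma_E\rho_E^2/\zeta$ with $\Im F_0\ge0$. For $a,b$ in the closed upper half-plane, $|\Im a-\Im b|^2\le|a-b||a+b|$. Hence, for $\zeta=s$ or $\zeta=s+i$,
$$
\big|\sqrt y\,\Im F(E+y\zeta)-\Im F_0(\zeta)\big|\le\sum_{E'\ne E}\rho_{E'}\big|s+(E-E')/y\big|^{-1/2}.
$$
The integral of each term over $|s|\le R$ is at most $4\sqrt R\rho_{E'}$ and tends to zero with $y$. It follows that
\begin{equation}\label{eq:blowup}
y\,g_y(E+ys)\to\rho_E\Phi(-\sigma_Es)\quad\text{in }L^1_{\rm loc},\qquad \Phi(s)=\frac1\pi\big(\mathbf1_{s>0}\,s^{-1/2}-\Re(s+i)^{-1/2}\big).
\end{equation}
Here $\Phi(s)=O(|s|^{-3/2})$ at infinity, and $\widehat\Phi(u)=(1-e^{-u})(\pi u)^{-1/2}e^{-i\pi/4}$ for $u>0$. In particular $\int\Phi=0$.

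Let $\cE'\subset\cE$ be finite and $R>1$, and put $U=\bigcup_{E\in\cE'}(E-Ry,E+Ry)$. The union is disjoint for small $y$. By \eqref{eq:gy},
$$
\int_{\R\setminus U}|g_y|=2\int_{\R\setminus U}(g_y)_++\int_Ug_y.
$$
By \eqref{eq:onesided}, the first term is at most $C\sum_{E\notin\cE'}\rho_E+CR^{-1/2}$. By \eqref{eq:blowup} and $\int\Phi=0$, the second is $O(R^{-1/2})+o(1)$. The constants do not depend on $\cE'$. Again by \eqref{eq:blowup},
$$
\int_Ue^{-itx}g_y(x)\,dx=\frac{1-e^{-1}}{\sqrt\pi}\sum_{E\in\cE'}\rho_Ee^{-itE+i\sigma_E\pi/4}+O(R^{-1/2})+o(1).
$$
Insert these estimates in \eqref{eq:gy}. Letting $t\to\infty$, and then $R\to\infty$ and $\cE'\uparrow\cE$, proves \eqref{eq:refl-asym}.
\end{proof}

\section{The hyperbolic splitting and the heights of the gaps}

\subsection{Preliminaries}

Let $v$ be holomorphic for $|\Im\theta|<h$. For $0\le r<h$ put $\T_r=\{\theta\in\C/\Z:|\Im\theta|\le r\}$ and $\|F\|_r=\sup_{\T_r}\|F\|$. For a frequency $\omega$, possibly rational, write
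$$
A_n(\theta)=A_E(\theta+(n-1)\omega)\cdots A_E(\theta).
$$
This matrix maps $(\psi_0,\psi_{-1})$ to $(\psi_n,\psi_{n-1})$ for solutions of $H_{\omega,\theta}\psi=E\psi$. Let $\Sigma_\omega$ be the union of the spectra of $H_{\omega,\theta}$ over real $\theta$. Energies stay in a bounded set, and constants may depend on $v$ and on the strips used. We collect three standard facts.

\begin{lemma}\label{lem:basic}
Let $0\le r<h$.

{\rm(a)} The quantity $\inf\{\|(H_{\omega,\theta}-E)\psi\|:\theta\in\T_r,\ \|\psi\|=1\}$ is $1/2$-H\"older in $\omega$, uniformly in $E$. For $r=0$ it equals $\dist(E,\Sigma_\omega)$.

{\rm(b)} Let $\mathcal K$ be a compact set of pairs $(\alpha,E)$ with $\alpha$ irrational and $L(E;y)=0$ for $|y|<h$. For each $\eta>0$ there are $C$ and a neighborhood of $\mathcal K$ in $\R\times\C$ on which $\|A_n\|_r\le Ce^{\eta n}$ for all $n\ge0$.

{\rm(c)} Let $\omega=p/q$ and $\theta\in\T$. If $H_{\omega,\theta}$ has no spectrum in $(E_-,E_+)$, then on this interval
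$$
|\tr A_q(\theta)|\ge2\cosh\big(cq\sqrt{(E-E_-)(E_+-E)}\big).
$$
\end{lemma}

\begin{proof}
(a) The argument of \cite{AMS} does not need self-adjointness. Let $\chi_j$ be the $\ell^2$-normalized tent function on $[j-n,j+n]$. Then $\sum_j\|\chi_j\psi\|^2=\|\psi\|^2$ and $\sum_j\|[H_{\omega,\theta},\chi_j]\psi\|^2\le Cn^{-2}\|\psi\|^2$. On the support of $\chi_j$, the potentials of $H_{\omega,\theta}$ and $H_{\omega',\theta+j(\omega-\omega')}$ differ by at most $Cn|\omega-\omega'|$. So the two infima differ by at most $C(n|\omega-\omega'|+1/n)$, and we optimize in $n$.

(b) Apply the uniform subadditive ergodic theorem \cite{Furman} on both boundary circles, and then the maximum principle. Each point of $\mathcal K$ has an $n$ with $\|A_n\|_r<e^{\eta n}$. This is an open condition, so submultiplicativity and compactness give the claim.

(c) On the gap, $q^{-1}\operatorname{arcosh}|\frac12\tr A_q|$ is the Green function of the complement of the spectrum. Let $m$ be the midpoint of $(E_-,E_+)$ and let $B$ be a large constant. This Green function dominates that of the larger set $\{x:E_+-m\le|x-m|\le B\}$, which equals
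$$
\frac12\operatorname{arcosh}\Big(1+\frac{2(E-E_-)(E_+-E)}{B^2-(E_+-m)^2}\Big).\qedhere
$$
\end{proof}

Let $E$ be real. We call $(\omega,E)$ \emph{hyperbolic on $\T_r$} if $H_{\omega,\theta}-E$ is invertible for all $\theta\in\T_r$. Let $g_{m,n}=g_{n,m}$ be the entries of the inverse. Applying the inverse to $\psi_0\delta_{-1}-\psi_{-1}\delta_0$ shows that every solution $\psi$ is uniquely the sum of a solution decaying at $+\infty$ and one decaying at $-\infty$. On initial data, the projection onto the first summand is
\begin{equation}\label{eq:Pi}
\Pi(\theta)=\begin{pmatrix}g_{0,-1}&-g_{0,0}\\ g_{-1,-1}&1-g_{-1,0}\end{pmatrix},\qquad\text{and}\qquad (A_n\Pi)_{12}=-g_{n,0}\quad(n\ge0).
\end{equation}
It has rank one, is holomorphic near $\T_r$, and satisfies
\begin{equation}\label{eq:inv}
\Pi(\theta+j\omega)=A_j(\theta)\Pi(\theta)A_j(\theta)^{-1}.
\end{equation}
The case $n=1$ of \eqref{eq:angle} below appears in \cite{AvilaKAM}.

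\begin{lemma}\label{lem:angle}
Let $(\omega,E)$ be hyperbolic on $\T_r$, and let $L=\lim_n\frac1n\int_\T\log\|A_n\|$. For $|y|\le r$ and $n\ge1$,
\begin{gather}
\int_\T\log\|A_n\Pi(x+iy)\|\,dx\le\log\|\Pi\|_r-nL,\label{eq:mean}\\
\min_{x\in\T}\|\Pi(x+iy)\|\le\frac{\|A_n\|_r^2\,\|A_n^*A_n-I\|_r}{2nL}.\label{eq:angle}
\end{gather}
\end{lemma}

\begin{proof}
Let $s,u$ be unit vectors spanning the range and the kernel of $\Pi$. Then $\|\Pi\|=|\det(u,s)|^{-1}$ and $\|A_n\Pi\|=\|A_ns\|\|\Pi\|$. On the circle $\Im\theta=y$, the means of $\log\|A_nu\|$ and $\log\|A_ns\|$ are $nL(E;y)$ and $-nL(E;y)$. Since $L(E;y)$ is convex and even in $y$, it is at least $L$. This gives \eqref{eq:mean}.

The eigenvalues of $uu^*-ss^*$ are $\pm|\det(u,s)|$, and $\|A_ns\|\ge\|A_n\|^{-1}$. Hence
$$
\log\frac{\|A_nu\|}{\|A_ns\|}\le\frac{\tr\big((A_n^*A_n-I)(uu^*-ss^*)\big)}{2\|A_ns\|^2}\le\frac{\|A_n\|^2\|A_n^*A_n-I\|}{\|\Pi\|}.
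$$
Integration over the circle gives \eqref{eq:angle}.
\end{proof}

For real $\theta$, let $\varphi(\theta)$ be the angle of the stable direction and $R_\varphi$ the rotation by $\varphi$. With $\kappa=\Pi_{12}-\Pi_{21}$, we have
\begin{equation}\label{eq:frame}
\Pi=R_\varphi\begin{pmatrix}1&\kappa\\0&0\end{pmatrix}R_{-\varphi},\qquad f:=\Pi_{11}-\Pi_{22}+i(\Pi_{12}+\Pi_{21})=e^{2i\varphi}(1+i\kappa).
\end{equation}
In particular $|f|=\|\Pi\|\ge1$ and $|\varphi'|+|\kappa'|\le C\|\Pi'\|$.

\begin{lemma}\label{lem:wind}
If $E\in G_k$ and $(\alpha,E)$ is hyperbolic on $\T_r$ with $r>0$, then
$$
1\le\min_\T\|\Pi\|\le C_re^{-2\pi r|k|}\|\Pi\|_r.
$$
\end{lemma}

\begin{proof}
By gap labelling \cite{JM,Johnson}, the map $\varphi:\T\to\R/\pi\Z$ has degree $\pm k$. So $f$ has winding number $\pm k$. Let $P$ be the part of the Fourier series of $f$ with frequencies $|m|<|k|$. A zero-free trigonometric polynomial of degree less than $|k|$ winds fewer than $|k|$ times. Hence $|f|\le|f-P|$ somewhere on $\T$. Finally $\|f-P\|_0\le C_re^{-2\pi r|k|}\|\Pi\|_r$.
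\end{proof}

The next lemma replaces the Brownian motion estimate of \cite{AvilaKAM}. We prove it by Carleman's method \cite{Carleman}, which gives the constant $\pi$ in the exponent.

\begin{lemma}\label{lem:carleman}
Let $u$ be continuous and subharmonic near $\T_{r_2}$. Let $0\le r_1<r_2$ and $0<\ell\le\min(\frac12,r_2-r_1)$. Suppose that every closed horizontal segment of length $\ell$ in $\T_{r_2}$ contains a point where $u\le m$. Then
$$
\sup_{\T_{r_1}}\,(u-m)_+\le C\ell^{-1/2}e^{-\pi(r_2-r_1)/\ell}\sup_{\T_{r_2}}\,(u-m)_+,
$$
with an absolute constant $C$.
\end{lemma}

\begin{proof}
By mollifying $u$ and composing with a smooth convex function, we can approximate $(u-m)_+$ uniformly by smooth subharmonic functions $w\ge0$ that vanish where $u\le m$. It suffices to estimate such a $w$. Put $g(y)=\|w(\cdot+iy)\|_{L^2(\T)}$. Where $g>0$,
$$
gg''+g'^2=\int(w_y^2+ww_{yy})\,dx\ge\int(w_y^2+w_x^2)\,dx\ge g'^2+(\pi/\ell)^2g^2.
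$$
The last step uses the Cauchy--Schwarz inequality, and Wirtinger's inequality between consecutive zeros of $w$. Comparison with $\cosh(\pi y/\ell)$ gives $g(y)\le2e^{-\pi(r_2-|y|)/\ell}\sup w$. Now apply the sub-mean value inequality to $w^2$ on discs of radius $\ell$.
\end{proof}

We verify the hypothesis of this lemma along orbits. If $p/q$ is in lowest terms and $0\le j<q$, the point $j\omega$ is displaced from $jp/q$ by at most $|q\omega-p|$, always in the same direction. Therefore
\begin{equation}\label{eq:net}
\{j\omega:0\le j<q\}\ \text{ meets every closed arc of length }\ 1/q+|q\omega-p|.
\end{equation}

\subsection{Bounds for the projection}

For Theorem~\ref{thm:amo}(iii) we need estimates that are uniform in the frequency. For the rest of this section, fix a compact interval $J$, a number $0<\beta'<\pi h$, and a compact set $\mathcal F$ of irrationals. We assume that, for some $C_0$ and all $\alpha\in\mathcal F$,
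\begin{equation}\label{eq:F}
q_{n+1}\le C_0e^{\beta'q_n}\quad\text{for all }n,\qquad L(E;y)=0\quad\text{for }E\in\Sigma_\alpha\cap J,\ |y|<h.
\end{equation}
All estimates below are uniform in $\alpha\in\mathcal F$. The energy $E$ lies in a bounded gap $G_k\subset J$, and $d=\dist(E,\Sigma_\alpha)$. By Lemma~\ref{lem:basic}(a), the pairs $(\alpha,E')$ with $\alpha\in\mathcal F$ and $E'\in\Sigma_\alpha\cap J$ form a compact set. So Lemma~\ref{lem:basic}(b) applies as $d\to0$.

\begin{lemma}\label{lem:apriori}
For each $r<h$ there is $c_1>0$ with the following property. If $d$ is sufficiently small and $Q$ is a denominator of $\alpha$ with $d\ge e^{-c_1Q}$, then $(\alpha,E)$ is hyperbolic on $\T_r$ and $\log\|\Pi\|_r\le Q$.
\end{lemma}

\begin{proof}
Put $\delta=\frac14\min(1,h-r)$, $r_j=r+j\delta$, $c_1=\delta/100$ and $d_0=e^{-c_1Q}$. Note that $Q$ is large when $d$ is small. Let $\omega=P'/Q'$ be the last convergent of $\alpha$ with $Q'\le e^{\delta Q}$. Then
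$$
Q\le Q'\le e^{\delta Q},\qquad|\alpha-\omega|\le e^{-\delta Q}.
$$
Until the last paragraph we work with the frequency $\omega$. By Lemma~\ref{lem:basic}(a) and (b),
$$
\dist(E,\Sigma_\omega)\ge d_0/2,\qquad \|A_n\|_{r_3}\le Ce^{c_1n}.
$$
By Lemma~\ref{lem:basic}(c), $L\ge cd_0$, and $D=\tr A_{Q'}$ satisfies $|D|\ge2+cd_0^2$ on $\T$.

The function $D$ is $1/Q'$-periodic. So on $\T_{r_2}$ it differs from its mean by at most $Ce^{(c_1-2\pi\delta)Q'}=o(d_0^2)$. Hence $|D|\ge2+cd_0^2$ on $\T_{r_2}$, with a smaller $c$, and $(\omega,E)$ is hyperbolic there. As $\Pi$ is a spectral projection of $A_{Q'}$,
$$
\|\Pi\|\le2\|A_{Q'}\|\,|D^2-4|^{-1/2},\qquad\text{so}\qquad\log\|\Pi\|_{r_2}\le Q'\le e^{\delta Q}.
$$

By \eqref{eq:angle} with $n=1$, each horizontal circle in $\T_{r_2}$ has a point where $\|\Pi\|\le C/d_0$. By \eqref{eq:inv}, $\|\Pi\|\le Ce^{3c_1Q}$ on the first $Q$ points of its orbit. Since $\|Q\omega\|_{\R/\Z}\le1/Q$, \eqref{eq:net} allows us to apply Lemma~\ref{lem:carleman} with $\ell=2/Q$. We get
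$$
\log\|\Pi\|_{r_1}\le3c_1Q+C+CQ^{1/2}e^{-\pi\delta Q/2}e^{\delta Q}\le4c_1Q.
$$

We repeat this argument for $u_n=\log\|A_n\Pi\|$. By \eqref{eq:mean}, each horizontal circle in $\T_{r_1}$ has a point where $u_n\le4c_1Q-cd_0n$. Since
$$
(A_n\Pi)(\theta+j\omega)=A_j(\theta+n\omega)\,(A_n\Pi)(\theta)\,A_j(\theta)^{-1},
$$
we have $u_n\le m:=7c_1Q-cd_0n$ on the first $Q$ points of its orbit. Also $u_n-m\le Cn$ on $\T_{r_1}$. By Lemma~\ref{lem:carleman}, on $\T_r$,
$$
u_n\le m+CnQ^{1/2}e^{-\pi\delta Q/2}\le7c_1Q-cd_0n/2,\qquad n\ge0.
$$
By \eqref{eq:Pi}, covariance and Schur's test, $\|(H_{\omega,\theta}-E)^{-1}\|\le Ce^{8c_1Q}$ on $\T_r$.

Since $8c_1<\delta/2$, Lemma~\ref{lem:basic}(a) shows that $H_{\alpha,\theta}-E$ is bounded below by $e^{-9c_1Q}$ for $\theta\in\T_r$. The same holds for its adjoint, which is its complex conjugate. So it is invertible, and \eqref{eq:Pi} gives $\|\Pi\|_r\le1+e^{9c_1Q}$ for the frequency $\alpha$.
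\end{proof}

\begin{proposition}\label{prop:proj}
Let $0<r_0<h-\beta'/\pi$. For large $|k|$ and $E\in G_k$, the pair $(\alpha,E)$ is hyperbolic on $\T_{r_0}$. As $|k|\to\infty$,
$$
\|\Pi\|_{r_0}\le L(E)^{-1-o(1)},\qquad L_k\le e^{-(2\pi r_0-o(1))|k|}.
$$
\end{proposition}

\begin{proof}
Choose $r<h$ with $\pi(r-r_0)>\beta'$, and let $c_1$ be given by Lemma~\ref{lem:apriori}. For small $d$, let $q<Q$ be the consecutive denominators with $e^{-c_1Q}\le d<e^{-c_1q}$. Then $q\to\infty$ as $d\to0$, and $\log\|\Pi\|_r\le Q$.

By \eqref{eq:angle}, \eqref{eq:inv} and Lemma~\ref{lem:basic}(b), each horizontal circle in $\T_r$ contains $q$ consecutive orbit points where $\|\Pi\|\le e^{o(q)}/L(E)$. By \eqref{eq:net}, Lemma~\ref{lem:carleman} applies with $\ell=1/q+1/Q$ and gives
$$
\log\|\Pi\|_{r_0}\le\log\frac1{L(E)}+o(q)+Cq^{1/2}Qe^{-\pi(r-r_0)/\ell}.
$$
The last term tends to zero. Indeed, if $Q\le q^2$ we use $1/\ell\ge q/2$. If $Q>q^2$ we use $1/\ell\ge q-1$ and $Q\le C_0e^{\beta'q}$. Since $q\le c_1^{-1}\log(1/d)$, we obtain
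\begin{equation}\label{eq:proj-d}
\|\Pi\|_{r_0}\le d^{-o(1)}/L(E),\qquad d\to0.
\end{equation}

The Combes--Thomas estimate gives $L(E)\ge cd$. So \eqref{eq:proj-d} and Lemma~\ref{lem:wind} imply $d^2\le Ce^{-2\pi r_0|k|}$ whenever $d$ is small. Hence $\gamma_k\to0$ uniformly as $|k|\to\infty$, and \eqref{eq:proj-d} then applies on all of $G_k$.

By the Thouless formula and \eqref{eq:Pi}, $L'(E)=\int_\T\Pi_{12}\,d\theta$. Thus $|(L^2)'|\le2L\|\Pi\|_0\le2d^{-1/2}$ on $G_k$. By Lemma~\ref{lem:basic}(b), $L$ tends to zero at the ends of $G_k$. Integrating, we get $L(E)^2\le4\sqrt d$. So $d^{-o(1)}$ may be replaced by $L(E)^{-o(1)}$ in \eqref{eq:proj-d}. The bound for $L_k$ now follows from Lemma~\ref{lem:wind}.
\end{proof}

\subsection{Gaining the small denominator}

\begin{proposition}\label{prop:height}
There is $c>0$ such that $L_k\le e^{-c|k|}\epsilon_k$ for all $\alpha\in\mathcal F$ and all $G_k\subset J$ with $|k|\ge1/c$.
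\end{proposition}

\begin{proof}
Otherwise there is a sequence of pairs $(\alpha,k)$ with $|k|\to\infty$ and $L_k\ge e^{-o(|k|)}\epsilon_k$. Take $E\in G_k$ with $L:=L(E)=L_k$. Let $q\le2|k|<Q$ be consecutive denominators, and let $p/q$ be the corresponding convergent. Then $q\to\infty$ and
$$
\epsilon:=\epsilon_k=|q\alpha-p|\ge\frac1{2Q}\ge ce^{-\beta'q}.
$$
Fix $r_0$ as in Proposition~\ref{prop:proj}. Its bound for $L_k$ forces $|k|=O(q)$. Therefore
\begin{equation}\label{eq:regime}
e^{-o(q)}\epsilon\le L\le e^{-cq},\qquad\|\Pi\|_{r_0}\le e^{Cq}.
\end{equation}
The three lines theorem gives $\|\Pi\|_{1/q}\le C\|\Pi\|_0$, so $\|\Pi'\|_0\le Cq\|\Pi\|_0$. Choose $r\in(r_0,h)$ with $\pi r>\beta'$, and then $r_1<r_0$ with
\begin{equation}\label{eq:r1}
\pi r_1>\beta'r_0/r.
\end{equation}
For $0\le j\le q$, both $\|A_j\|_r$ and $\|A_j'\|_0$ are at most $e^{o(q)}$.

We will use a sampling inequality. If $F$ is holomorphic near $\T_\varrho$ and $\theta\in\T$, then
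\begin{equation}\label{eq:sample}
\|F\|_0\le q\max_{0\le j<q}\|F(\theta+j\alpha)\|+q\epsilon\|F'\|_0+C_\varrho e^{-\pi\varrho q}\|F\|_\varrho.
\end{equation}
To see this, take the discrete Fourier transform of the values $F(\theta+jp/q)$. It recovers each Fourier coefficient with $-q/2<m\le q/2$, up to the other coefficients in the same class modulo $q$. The coefficients with $|m|\ge q/2$ have total norm at most $C_\varrho e^{-\pi\varrho q}\|F\|_\varrho$. Finally, $|j\alpha-jp/q|\le\epsilon$.

\smallskip\noindent\emph{Step 1: the matrix $A_q$ at one point.}
The mean of $\log\|A_qs\|$ over $\T$ is $-qL$, so this value is attained at some $\theta_*\in\T$. Put $\tilde\theta=\theta_*+q\alpha-p$. For a sign $\sigma$ and a real number $b$,
$$
A_q(\theta_*)=\sigma R_{\varphi(\tilde\theta)}\begin{pmatrix}e^{-qL}&b\\0&e^{qL}\end{pmatrix}R_{-\varphi(\theta_*)}.
$$
By \eqref{eq:inv} and \eqref{eq:frame}, $b=e^{-qL}\kappa(\theta_*)-e^{qL}\kappa(\tilde\theta)$. Put $Y=A_q-\sigma I$ and $M=L\|\Pi\|_0$. Since $qL\to0$,
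$$
\|Y(\theta_*)\|\le C\big(\epsilon\|\Pi'\|_0+qL\|\Pi\|_0\big)\le e^{o(q)}M.
$$
Note also that $M\ge e^{-o(q)}\epsilon\ge e^{-(\beta'+o(1))q}$.

\smallskip\noindent\emph{Step 2: the matrix $A_q$ in the strip.}
The identity $A_q(\theta+j\alpha)=A_j(\theta+q\alpha)A_q(\theta)A_j(\theta)^{-1}$ gives
$$
\|Y(\theta_*+j\alpha)\|\le e^{o(q)}\big(\|Y(\theta_*)\|+\epsilon\big),\qquad0\le j<q.
$$
Since $\pi r>\beta'$, inequality \eqref{eq:sample} with $\varrho=r$ yields $\|Y\|_0\le e^{o(q)}M$. By the three lines theorem,
$$
\|Y\|_{r_0}\le e^{o(q)}M^{1-r_0/r}\le e^{(\beta'r_0/r+o(1))q}M.
$$

\smallskip\noindent\emph{Step 3: the projection in the strip.}
We have $\|A_q^*A_q-I\|_{r_0}\le e^{o(q)}\|Y\|_{r_0}$. Apply \eqref{eq:angle} with $n=q$, and then \eqref{eq:inv}. Each horizontal circle in $\T_{r_0}$ contains $q$ consecutive orbit points where
$$
\|\Pi\|\le e^{(\beta'r_0/r+o(1))q}\|\Pi\|_0.
$$
By \eqref{eq:regime} and Lemma~\ref{lem:carleman} with $\ell=2/q$, the same bound holds on all of $\T_{r_1}$. In view of \eqref{eq:r1},
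\begin{equation}\label{eq:slow}
e^{-\pi r_1q}\|\Pi\|_{r_1}\le e^{-cq}\|\Pi\|_0.
\end{equation}

\smallskip\noindent\emph{Step 4: the contradiction.}
Apply \eqref{eq:sample} to $\Pi$, with $\varrho=r_1$, at a point where $\|\Pi\|$ is minimal. By \eqref{eq:regime} and \eqref{eq:slow}, the last two terms are $o(\|\Pi\|_0)$. So \eqref{eq:inv} gives $\|\Pi\|_0\le e^{o(q)}\min_\T\|\Pi\|$. But $2|k|\ge q$, so Lemma~\ref{lem:wind} and \eqref{eq:slow} give $\min_\T\|\Pi\|\le Ce^{-cq}\|\Pi\|_0$. These bounds are incompatible for large $q$.
\end{proof}

The passage from heights to relative lengths needs no arithmetic assumption.

\begin{lemma}\label{lem:rel}
If $k\ne0$ and $35L_k\le\epsilon_k$, then $\gamma_k\le70(L_k/\epsilon_k)\dist(G_k,G_l)$ for all $l\ne k$ with $|l|\le|k|$.
\end{lemma}

\begin{proof}
Let $m$ be the midpoint of $G_k$ and put $y=\gamma_k/2+\dist(G_k,G_l)$. The function $L$ is positive and harmonic off $\Sigma$. Harnack's inequality in the disc with diameter $G_k$ gives $L(m+i\gamma_k/4)\le3L_k$. Harnack's inequality in the upper half-plane then gives $L(m+iy)\le12L_ky/\gamma_k$. By the Thouless formula,
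$$
L(m+iy)-L(m)=\frac12\int\log\Big(1+\frac{y^2}{(x-m)^2}\Big)dN(x)\ge\frac{\log2}2\,\|(k-l)\alpha\|_{\R/\Z}\ge\frac{\log2}2\,\epsilon_k.
$$
Thus $\epsilon_k\le35L_k\big(\frac12+\dist(G_k,G_l)/\gamma_k\big)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}]
Take $\mathcal F=\{\alpha\}$ and $\beta(\alpha)<\beta'<\pi h$. The Combes--Thomas estimate and Proposition~\ref{prop:proj} give \eqref{eq:gap-rate}, because $r_0$ can be taken arbitrarily close to $h-\beta(\alpha)/\pi$. Proposition~\ref{prop:height} and Lemma~\ref{lem:rel} give \eqref{eq:gap-rel} for large $|k|$. Distinct gaps are at positive distance since $N$ is continuous, so the remaining $k$ are covered by enlarging $C$.
\end{proof}

\section{Concentration beyond the threshold}

In this section $v(\theta)=2\lambda\cos2\pi\theta$ with $0<\lambda<1$, and $h=\frac1{2\pi}\log\lambda^{-1}$.

\begin{proposition}\label{prop:conc}
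Let $\alpha_*$ be irrational and $\delta>0$. There is $C$ such that the following holds for every convergent $p/q$ of $\alpha_*$ with $q$ large. Let $\alpha$ be irrational and suppose that
$$
\Lambda:=\frac{\lambda^{q/2}e^{-\delta q}}{|q\alpha-p|}\ge e^{\delta q}.
$$
Then, for the frequency $\alpha$:

{\rm(a)} for every $\theta_0\in\T$ there is an interval $I$ with $|I|=e^{-\Lambda/C}$ and $\mu_{\theta_0}(I)\ge\Lambda^{-C}$;

{\rm(b)} there is $E\in\Sigma$ with $L(E+ie^{-\Lambda/C})\ge\Lambda^{-C}$.
\end{proposition}

Put $\omega=p/q$, $\epsilon=q\alpha-p$ and $\hbar=\lambda^{q/2}$, so that $|\epsilon|\le\hbar e^{-2\delta q}$. Given $\theta_0$, choose $\sigma=\pm1$ with $\sigma\cos2\pi q\theta_0\ge0$. For the frequency $\omega+\epsilon/q$ and the energy $z$, write
$$
M=\sigma A_q(\theta)=\frac t2I+X,\qquad X=\begin{pmatrix}a&b\\d&-a\end{pmatrix},\qquad D=a^2+bd=\frac{t^2}4-1.
$$
We regard these as functions of $(\theta,z,\epsilon)$ and denote partial derivatives by subscripts. At $\epsilon=0$, Chambers' formula (see \cite{AMS}) reads
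\begin{equation}\label{eq:chambers}
t=\sigma\Delta(z)-2\sigma\lambda^q\cos2\pi q\theta,
\end{equation}
where $\Delta$ is a polynomial independent of $\theta$.

We write $\cO(x)$ for a quantity bounded by $e^{o(q)}x$, uniformly in $\alpha$ and $\theta_0$. All frequencies below are within $o(1)$ of $\alpha_*$. By Lemma~\ref{lem:basic}(a), all energies at which we bound transfer matrices from above are within $o(1)$ of $\Sigma_{\alpha_*}$. So \eqref{eq:amo-strip}, Lemma~\ref{lem:basic}(b) and the Leibniz rule show that $M$ and its derivatives of any fixed order in $(\theta,z,\epsilon)$ are $\cO(1)$ on $\T_r$, for each $r<h$. We also use the identities
\begin{equation}\label{eq:Z}
\partial_zA_z=-A_zZ,\qquad A_z(\theta')=A_z(\theta)\big(I+(v(\theta')-v(\theta))Z\big),\qquad Z=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\end{equation}
for the one-step matrix $A_z$.

\subsection{Choice of a band edge}

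\begin{lemma}\label{lem:edge}
There are a band edge $E_0$ of $H_{\omega,\theta_0}$ and a phase $\theta_1$ with $\sigma\cos2\pi q\theta_1=-1$ such that the following holds. Let a superscript $0$ denote evaluation at $z=E_0$, $\epsilon=0$, and put $\kappa=t_z^0=\sigma\Delta'(E_0)$. Then $t^0(\theta_0)=2$, and $|b^0(\theta_0)|$, $|b^0(\theta_1)|$ and $|\kappa|$ are all at least $e^{-o(q)}$.
\end{lemma}

\begin{proof}
In this proof $\epsilon=0$. We first find a gap of $H_{\omega,\theta_0}$, of length at least $c/q$, on which $t>2$. An unbounded gap will do unless $\sigma=-1$ and $q$ is even.

In that case, consider $H_{\omega,0}$ on sequences with $\psi_{n+q}=-\psi_n$. Its eigenvalues are the endpoints of the $q/2$ gaps, possibly closed, on which $t\ge2$. The even sequences have coordinates $\psi_0,\dots,\psi_{q/2-1}$, and the odd ones have coordinates $\psi_1,\dots,\psi_{q/2}$. The traces of $H_{\omega,0}$ on these two subspaces differ by $v(0)-v(p/2)=4\lambda$. The odd eigenvalues are $q/2$ distinct Dirichlet eigenvalues, and the closure of each bounded gap contains exactly one Dirichlet eigenvalue \cite{Teschl}. So each of our gaps has one odd and one even endpoint, and one of them has length at least $8\lambda/q$. On its middle third, $t\ge2+c$ by Lemma~\ref{lem:basic}(c). By \eqref{eq:chambers}, $t>2$ there for every real phase. This gives the required gap.

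On a bounded gap, $g_{0,0}$ has derivative at least $c$ in $E$. Near the end of an unbounded gap, $|g_{0,0}|\ge c$. So our gap has an endpoint $E_0$ such that $|g_{0,0}(E)|\ge c/q$ for $E$ in the gap with $|E-E_0|\le c/q$. As $\Pi$ is a spectral projection of $M$, \eqref{eq:Pi} and Lemma~\ref{lem:basic}(c) give, for these $E$,
$$
|b(\theta_0,E)|=|g_{0,0}|\sqrt{t^2-4}\ge c\sqrt{|E-E_0|/q}.
$$
Let $B=\cO(1)$, $B\ge1$, bound $|b_z|$ on this interval. Taking $|E-E_0|=c'/(qB^2)$ with $c'$ small, we obtain $|b^0(\theta_0)|\ge c/(qB)$.

By \eqref{eq:Z}, $\kappa=-\sum_{j=0}^{q-1}b^0(\theta+j\omega)$ for every $\theta$. The matrices $X^0(\theta_0+j\omega)$ are nilpotent and conjugate in $\mathrm{SL}(2,\R)$, so no two of their upper right entries have opposite signs. Hence $|\kappa|\ge|b^0(\theta_0)|$. The same identity shows that $|b^0|\ge|\kappa|/q$ at one of the $q$ points where $\sigma\cos2\pi q\theta=-1$.
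\end{proof}

\subsection{The effective equation}

For $i=0,1$, let $U_i\subset\T$ be the arc of radius $e^{-\delta q}$ about $\theta_i$.

\begin{lemma}\label{lem:eff}
There is a real affine function $w$ of slope $\kappa/\hbar^2$ with the following property. Let
$$
J=\{E:-1\le w(E)\le-1/4\},\qquad z=E+iy,\quad E\in J,\quad0\le y\le\lambda^{2q}.
$$
Let $H_{\alpha,\theta_0}\psi=z\psi$ and $x_j=\sigma^j\psi_{jq}$. If $\theta_0+j\epsilon\in U_i$, then
\begin{equation}\label{eq:eff}
P_j(x_{j+1}-x_j)-P_{j-1}(x_j-x_{j-1})=\hbar^2w_jx_j,\qquad P_j=\frac{b^0(\theta_i)}{b(\theta_0+j\epsilon,z,\epsilon)}.
\end{equation}
Here $P_j$ and $P_{j-1}$ equal $1+o(1)$ and have imaginary parts $o(\hbar^2)$. Moreover $w_j=w(E)+o(1)$ if $i=0$, and $\Re w_j\ge1-o(1)$ if $i=1$.
\end{lemma}

\begin{proof}
By \eqref{eq:chambers}, on $\T$ the functions $t^0-2$, $t_\theta^0$, $D^0$, $D^0_\theta$ and $D_z^0-\kappa$ are all $\cO(\lambda^q)$. At $z=E_0$, $\epsilon=0$, define
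$$
\Gamma=\frac12\tr\big(X[X_\theta,X_z]\big)=\det\begin{pmatrix}a&b&d\\a_\theta&b_\theta&d_\theta\\a_z&b_z&d_z\end{pmatrix},\qquad\Omega=t_\epsilon^0-\frac\Gamma\kappa.
$$
The function $\Omega$ is entire in $\theta$, real on $\T$, and $\cO(1)$ on each $\T_r$ with $r<h$.

\smallskip\noindent\emph{Step 1: $\Omega$ is almost constant.}
Write $A$ for the one-step matrix. From $M(\theta+\alpha)=A(\theta+\epsilon)M(\theta)A(\theta)^{-1}$ and \eqref{eq:Z},
$$
t(\theta+\omega+\epsilon/q)=t(\theta)+\big(v(\theta+\epsilon)-v(\theta)\big)b(\theta).
$$
Differentiating at $\epsilon=0$, we get on $\T$
\begin{equation}\label{eq:teps}
t^0_\epsilon(\theta+\omega)-t_\epsilon^0(\theta)=v'b^0+\cO(\lambda^q).
\end{equation}
At $\epsilon=0$ we have $X(\theta+\omega)=AXA^{-1}$. By \eqref{eq:Z},
$$
X_\theta(\theta+\omega)=A\big(X_\theta+v'[Z,X]\big)A^{-1},\qquad X_z(\theta+\omega)=A\big(X_z-[Z,X]\big)A^{-1}.
$$
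Since $X^2=DI$ and $XZ+ZX=bI$, we have $[X,[Z,X]]=2bX-4DZ$. Hence
$$
\begin{aligned}
\Gamma(\theta+\omega)-\Gamma(\theta)&=\tfrac12\tr\big([X,[Z,X]]\,(v'X_z+X_\theta)\big)\\
&=b(v'D_z+D_\theta)-2D(v'b_z+b_\theta)=\kappa v'b^0+\cO(\lambda^q).
\end{aligned}
$$
With \eqref{eq:teps}, this gives $\Omega(\theta+\omega)-\Omega(\theta)=\cO(\lambda^q)$ on $\T$. So $\Omega$ is within $\cO(\lambda^q)$ of the average of its $q$ translates. This average is $1/q$-periodic, so it is within $\cO(e^{-2\pi rq})$ of its mean $\bar\Omega$, for every $r<h$. Since $e^{-2\pi h}=\lambda$,
\begin{equation}\label{eq:Omega}
\Omega=\bar\Omega+\cO(\lambda^q)\qquad\text{on }\T.
\end{equation}
We define $w(z)=\hbar^{-2}\big(\kappa(z-E_0)+\epsilon\bar\Omega\big)$.

\smallskip\noindent\emph{Step 2: the scalar recurrence.}
Put $\zeta=|\epsilon|+\lambda^q$. Then $z-E_0=\cO(\zeta)$, and the assumption on $\epsilon$ gives $\cO(\zeta^2)=o(\hbar^2)$. By Lemma~\ref{lem:edge}, within distance $|\epsilon|$ of $U_i$ we have $b=(1+o(1))b^0(\theta_i)$ and $\Im b=\cO(y)$. This proves the assertions about $P_j$ and $P_{j-1}$.

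Let $\theta=\theta_0+j\epsilon$ and $x_j'=\sigma^j\psi_{jq-1}$. Then
\begin{equation}\label{eq:two}
x_{j+1}=M_{11}(\theta)x_j+b(\theta)x_j',\qquad x_{j-1}=M_{22}(\theta-\epsilon)x_j-b(\theta-\epsilon)x_j'.
\end{equation}
Eliminating $x_j'$ gives \eqref{eq:eff} with $\hbar^2w_j=P_jW(\theta)$, where
$$
W(\theta)=t(\theta)-2-b(\theta)\big(\phi(\theta)-\phi(\theta-\epsilon)\big),\qquad\phi=\frac{M_{22}-1}b=\frac{t/2-1-a}b.
$$
By Taylor's formula, on $U_i$,
$$
W=t^0-2+\kappa(z-E_0)+\epsilon\Big(t_\epsilon-\frac{ab_\theta-ba_\theta}b\Big)^0+\cO(\zeta^2).
$$
In the determinant defining $\Gamma$, multiply the third column by $b$, and add to it $2a$ times the first and $d$ times the second. It becomes $(2D,D_\theta,D_z)$. Thus, at $z=E_0$, $\epsilon=0$,
$$
\begin{aligned}
b\Gamma&=2D(a_\theta b_z-b_\theta a_z)-D_\theta(ab_z-ba_z)+D_z(ab_\theta-ba_\theta)\\
&=\kappa(ab_\theta-ba_\theta)+\cO(\lambda^q).
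\end{aligned}
$$
So the coefficient of $\epsilon$ in $W$ is $\Omega+\cO(\lambda^q)$. By \eqref{eq:chambers} and \eqref{eq:Omega},
$$
\hbar^{-2}W(\theta)=w(E)+2\sigma\cos2\pi q\theta_0-2\sigma\cos2\pi q\theta+o(1).
$$
On $U_0$ this equals $w(E)+o(1)$. On $U_1$ its real part is at least $w(E)+2-o(1)\ge1-o(1)$.
\end{proof}

\subsection{Barriers and spectral mass}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
Write $H=H_{\alpha,\theta_0}$, $\mu=\mu_{\theta_0}$ and $\xi=e^{-\Lambda/5}$. Note that $e^q$ and $1/|\epsilon|$ are at most $\Lambda^C$, and that $|J|\ge e^{-Cq}$.

\smallskip\noindent\emph{Step 1: barriers.}
Call $j_*$ a \emph{barrier} if $\theta_0+j_*\epsilon$ is within $|\epsilon|$ of $\theta_1$ in $\T$. Put $m=\lfloor e^{-\delta q}/(2|\epsilon|)\rfloor$, so that $m\hbar=(\frac12+o(1))\Lambda$. We claim that at a barrier, every solution as in Lemma~\ref{lem:eff} satisfies
\begin{equation}\label{eq:barrier}
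|x_{j_*}|\le\xi\max\big(|x_{j_*-m}|,|x_{j_*+m}|\big).
\end{equation}
Put $Y_j=|P_j|(|x_{j+1}|-|x_j|)/\hbar$. Taking absolute values in \eqref{eq:eff} gives $Y_j-Y_{j-1}\ge\frac\hbar2|x_j|$ for $|j-j_*|\le m$. So either $Y_{j_*}\ge0$ or $Y_{j_*-1}\le0$. By symmetry, assume the former. Then $Y_j\ge0$ for $j_*\le j\le j_*+m$, and $|x_j|+Y_j$ grows by a factor at least $1+\hbar/2$ at each step. Hence
$$
(1+\hbar/2)^{m-1}|x_{j_*}|\le C\hbar^{-1}|x_{j_*+m}|,
$$
which implies \eqref{eq:barrier}.

\smallskip\noindent\emph{Step 2: the half-line measure.}
Divide $J$ into five equal consecutive intervals $J_1,\dots,J_5$. Let $\mu_+$ be the spectral measure of $\delta_1$ for the restriction of $H$ to $\{1,2,\dots\}$. We show that
\begin{equation}\label{eq:half}
\mu_+(J_i)\ge e^{-Cq},\qquad i=1,\dots,5.
\end{equation}
For $E\in J$, take the solution with $\psi_0=0$ and $\psi_1=1$. Its entries $\psi_1,\psi_2,\dots$ are the orthonormal polynomials of $\mu_+$, and $x_1=-b(\theta_0)$. Let $n=\lfloor R/\hbar\rfloor$, where $R$ is a large absolute constant. Then $\theta_0+j\epsilon\in U_0$ for $0\le j\le n$. The quantities $\tilde x_j=\hbar x_j/(P_0x_1)$ and $\tilde y_j=P_j(\tilde x_{j+1}-\tilde x_j)/\hbar$ satisfy
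$$
\tilde x_{j+1}=\tilde x_j+\hbar\tilde y_j/P_j,\qquad\tilde y_j=\tilde y_{j-1}+\hbar w_j\tilde x_j,\qquad\tilde x_0=0,\quad\tilde y_0=1.
$$
By Lemma~\ref{lem:eff} and Gronwall's inequality, uniformly for $E\in J$ and $0\le j\le n$,
$$
\tilde x_j=\frac{\sin\big(j\hbar\sqrt{-w(E)}\big)}{\sqrt{-w(E)}}+o(1).
$$
If $R$ is large enough, $\psi_{nq}$ therefore has at least three zeros in each $J_i$. By \eqref{eq:two}, we also have $\psi_l=\cO(\hbar^{-1})$ for $0\le l\le nq$. The Chebyshev--Markov--Stieltjes inequalities \cite[\S3.41]{Szego} show that an interval containing three consecutive zeros has $\mu_+$-measure at least $(\sum_{0<l<nq}\psi_l^2)^{-1}$, evaluated at the middle zero. This proves \eqref{eq:half}.

\smallskip\noindent\emph{Step 3: the mass of $J$.}
We claim that $\mu(J)\ge e^{-Cq}$. Suppose that $\mu(J)\le y^2$, where $y=e^{-C_1q}$ and $C_1$ is large. The Borel transform $F_{\rm out}$ of $\mu|_{\R\setminus J}$ is real on the interior of $J$, with derivative at least $c$. So $|F_{\rm out}|\ge c|J|$ on $J_i$ for $i=2$ or for $i=4$. For $E\in J_i$,
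$$
|F_\mu(E+iy)-F_{\rm out}(E)|\le Cy|J|^{-2}.
$$
We have $-1/F_\mu=z-v(\theta_0)+F_{\mu_+}+F_{\mu_-}$, where $\mu_-$ is the measure of the other half-line. Hence
$$
\Im F_{\mu_+}(E+iy)\le\frac{\Im F_\mu(E+iy)}{|F_\mu(E+iy)|^2}\le Cy|J|^{-4}.
$$
Integration over $J_i$ gives $\mu_+(J_i)\le Cy|J|^{-3}$. This contradicts \eqref{eq:half} when $C_1$ is large.

\smallskip\noindent\emph{Step 4: proof of {\rm(a)}.}
By the eigenfunction expansion, there is a measure $\nu$ such that $d\mu_{\theta_0,\delta_l}=(|\psi_l(E)|^2+|\tilde\psi_l(E)|^2)\,d\nu$ for all $l$, where $\psi(E)$ and $\tilde\psi(E)$ are solutions with energy $E$. So \eqref{eq:barrier} gives $\|\mathbf1_J(H)\delta_{qj_*}\|^2\le2\xi^2$ at every barrier.

Choose barriers $j_-<0<j_+$ with $|j_\pm|\le2/|\epsilon|$, and let $B=\Z\cap(qj_-,qj_+)$. Then $|B|\le\Lambda^C$. Let $\phi$ run over an orthonormal eigenbasis of the restriction of $H$ to $B$, with eigenvalues $E_\phi$. The vector $(H-E_\phi)\phi$ is supported on $\{qj_-,qj_+\}$, and its entries are at most $1$ in modulus. Thus $\|\mathbf1_J(H)(H-E_\phi)\phi\|\le3\xi$. Let $J'$ be the set of points of $J$ at distance more than $\sqrt\xi$ from all $E_\phi$. Then
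$$
\mu(J')\le\sum_\phi\|\mathbf1_{J'}(H)\phi\|^2\le9\xi|B|=o(\mu(J)).
$$
So one of the intervals $[E_\phi-\sqrt\xi,E_\phi+\sqrt\xi]$ has $\mu$-measure at least $\mu(J)/(2|B|)\ge\Lambda^{-C}$.

\smallskip\noindent\emph{Step 5: proof of {\rm(b)}.}
By Step 3 there is $E\in\Sigma\cap J$. Let $z=E+i\sqrt\xi$, let $\psi\ne0$ be a solution decaying at $+\infty$, and put $S_l=\sum_{n>l}|\psi_n|^2$. Green's identity gives $\sqrt\xi\,S_l=\Im(\psi_l\overline{\psi_{l+1}})$, so $S_l\le|\psi_l|^2/\xi$.

Choose barriers $j_1<j_2<\cdots$ with $1/(2|\epsilon|)\le j_{i+1}-j_i\le2/|\epsilon|$. By \eqref{eq:barrier}, $|\psi_{qj_{i+1}}|^2\le\xi^2S_{qj_i}$, and hence $S_{qj_{i+1}}\le\xi S_{qj_i}$. By uniform hyperbolicity and unique ergodicity, $l^{-1}\log S_l\to-2L(z)$. Therefore $L(z)\ge\Lambda|\epsilon|/(20q)\ge\Lambda^{-C}$. Since $L(E+iy)$ increases with $y>0$, this proves (b).
\end{proof}

\section{Proofs of the quasiperiodic applications}

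\subsection{Proof of Theorem~\ref{thm:general}}

Choose a compact interval $J\subset I$ whose interior contains $K$ and $\operatorname{supp}\chi$, and whose endpoints are not in $\partial\Sigma$. We may assume that $S=\Sigma\cap J$ is nonempty. Each of $b_0=\min S$ and $a_0=\max S$ is an edge of $\Sigma$ or an interior point of $\Sigma$. In the latter case it is at positive distance from the union of the gaps. List the bounded gaps $G_k$ of $S$ in order of nondecreasing $|k|$. By Theorem~\ref{thm:gaps}, the ratio $\tau$ associated with $G_k$ is at most $Ce^{-c|k|}$. So $S$ satisfies \eqref{eq:thick}. The arithmetic of $\alpha$ is not used again.

We now factor out a reflectionless measure on $S$. Let $\Sigma\cup J\subset(-B,B)$. The exponential representation of Herglotz functions gives
$$
F_{\mu_\theta}(z)=\frac1{B-z}\exp\int_{-B}^B\frac{\xi_\theta(x)}{x-z}\,dx,\qquad\xi_\theta(x)=\frac1\pi\arg F_{\mu_\theta}(x+i0)\in[0,1].
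$$
Since $L=0$ on $S$, Kotani's theorem \cite{Simon} gives $\xi_\theta=1/2$ almost everywhere on $S$, for almost every $\theta$. As $\xi_\theta$ is weak-$*$ continuous in $\theta$, this holds for every $\theta$. On each gap $F_{\mu_\theta}$ is increasing, so $\xi_\theta$ equals $1$ on an initial subinterval and $0$ on the rest. Consequently
$$
\frac1{a_0-z}\exp\int_{b_0}^{a_0}\frac{\xi_\theta(x)}{x-z}\,dx
$$
is the Borel transform of a measure $\tilde\mu_\theta\in\mathcal R(S)$, and $F_{\mu_\theta}=R_\theta F_{\tilde\mu_\theta}$ with
$$
R_\theta(z)=\exp\Big(\int_{-B}^{b_0}\frac{\xi_\theta(x)}{x-z}\,dx+\int_{a_0}^B\frac{\xi_\theta(x)-1}{x-z}\,dx\Big).
$$
The parts of these integrals that lie in $J$ contribute linear fractional factors, with poles only at the endpoints of $J$. So $R_\theta$ continues holomorphically across the interior of $J$. It is real there, nonnegative on $S$, and locally bounded uniformly in $\theta$. By Stieltjes inversion, $d\mu_\theta=R_\theta\,d\tilde\mu_\theta$ on the interior of $J$.

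Apply Theorem~\ref{thm:refl} to $\tilde\mu_\theta$, and call its coefficients $\tilde\rho_E(\theta)$. Then $\rho_E(\theta)=R_\theta(E)\tilde\rho_E(\theta)$ has the stated summability, and $\mu_\theta(X)\le C|X|^{1/2}$ for $X\subset K$. The triangle inequality
$$
\mu_{\theta,f}(X)^{1/2}\le\sum_n|f_n|\,\mu_{\theta+n\alpha}(X)^{1/2}
$$
extends the last bound to $f\in\ell^1$. The functions $\chi R_\theta$ form a bounded subset of $C_c^\infty$, and
$$
\widehat{\chi\mu_\theta}(t)=\frac1{2\pi}\int\widehat{\chi R_\theta}(s)\,\widehat{\tilde\mu_\theta}(t-s)\,ds.
$$
Since $|t|^{1/2}|\widehat{\tilde\mu_\theta}(t-s)|\le C(1+|s|)^{1/2}$, the Fourier bound follows. The asymptotic formula follows from \eqref{eq:refl-asym}, dominated convergence and Fourier inversion.

If $\Sigma\subset I$, take $K=\Sigma$ and $\chi=1$ on $\Sigma$. Then $\tilde\mu_\theta=\mu_\theta$, and we obtain \eqref{eq:bounds} and \eqref{eq:asym}. The series in \eqref{eq:asym} converges absolutely and has distinct frequencies, so taking logarithmic means gives \eqref{eq:avg}. Finally, comparing the coefficients of $z^{-2}$ in \eqref{eq:pf} gives $\sum_E\sigma_E\rho_E(\theta)^2E=1$. This bounds $\sum_E\rho_E(\theta)^2$ from below uniformly in $\theta$. \qed

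\subsection{Proof of Theorem~\ref{thm:amo}}

Let $h=\frac1{2\pi}\log\lambda^{-1}$, so that $\lambda<e^{-2\beta(\alpha)}$ means $\beta(\alpha)<\pi h$. Part (i) follows from \eqref{eq:amo-strip} and Theorem~\ref{thm:general}.

(ii) If $\beta(\alpha)>\pi h$ and $\delta$ is small, infinitely many convergents satisfy $|q\alpha-p|\le\lambda^{q/2}e^{-2\delta q}$. Proposition~\ref{prop:conc}(a) with $\alpha_*=\alpha$ shows that no $\mu_\theta$ is H\"older continuous. This is the first assertion in \eqref{eq:fail}. By positivity of the Fej\'er kernel,
$$
\mu_\theta(I)^2\le\frac CT\int_0^T|\widehat\mu_\theta(t)|^2dt,\qquad|I|=1/T.
$$
So a power bound for the averages, and hence one for $\widehat\mu_\theta$, would imply H\"older continuity. This gives the other two assertions.

(iii) We first construct a frequency satisfying \eqref{eq:fail}. At stage $i$, a finite string of partial quotients has been fixed. Let $\alpha_*$ be obtained by continuing it with $1$'s, and apply Proposition~\ref{prop:conc} with $\delta=1/i$. Choose a convergent $p/q$ of $\alpha_*$ beyond the string, so late that the intervals in (a) satisfy $\mu_\theta(I)\ge i|I|^{1/i}$ for all admissible $\alpha$. Fix the expansion up to $p/q$, followed by the partial quotient $\lceil\lambda^{-q/2}e^{2q/i}\rceil$. The resulting number $\alpha$ is admissible at every stage and has $\beta(\alpha)=\pi h$. So no $\mu_\theta$ is H\"older continuous, and \eqref{eq:fail} follows as before.

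For the other frequency, put
$$
\Theta(\alpha)=\sum_{k\ne0}\big(L_k/\epsilon_k\big)^{1/2},
$$
with $L_k=0$ for a closed gap. Each $L_k$ is a continuous function of the irrational number $\alpha$. Indeed, near a point $(\alpha,E)$ with $E\notin\Sigma_\alpha$, uniform hyperbolicity persists with the same label, and $L$ is continuous. Near a point with $E\in\Sigma_\alpha$, $L$ is small by Lemma~\ref{lem:basic}(b). Hence $\Theta$ is lower semicontinuous on the irrationals. By Proposition~\ref{prop:height}, it is finite and continuous on every set $\mathcal F$ as in \eqref{eq:F}.

Let $0<\beta_i\uparrow\pi h$ strictly, and let $\alpha_1$ have all partial quotients equal to $1$. Suppose that the partial quotients of $\alpha_i$ are eventually $1$. For large $n$, let $\alpha_{i,n}$ be obtained by changing the $(n+1)$-st partial quotient to $\lceil e^{\beta_iq_n}\rceil$. These numbers converge to $\alpha_i$. Together with $\alpha_i$ they form a compact set satisfying \eqref{eq:F} with $\beta'=\beta_{i+1}$. So we can choose $\alpha_{i+1}=\alpha_{i,n}$, with $n$ beyond all earlier changes, such that $\Theta(\alpha_{i+1})\le\Theta(\alpha_i)+2^{-i}$.

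The limit $\alpha$ has $\beta(\alpha)=\pi h$ and $\Theta(\alpha)<\infty$. By Lemma~\ref{lem:rel}, $\Sigma_\alpha$ satisfies \eqref{eq:thick}. The proof of Theorem~\ref{thm:general} now gives all conclusions of (i). \qed

\subsection{Proof of Corollary~\ref{cor:ids}}

By Aubry duality, replacing $\lambda$ by $1/\lambda$ only rescales $N$ and $\Sigma$. So we may take $\lambda<1$. If $|\log\lambda|>2\beta(\alpha)$, integrating \eqref{eq:bounds} over $\theta$ gives H\"older continuity, and Theorems~\ref{thm:gaps} and~\ref{thm:refl} give homogeneity.

If $|\log\lambda|<2\beta(\alpha)$, Proposition~\ref{prop:conc}(b) rules out any bound
\begin{equation}\label{eq:Lholder}
L(E+iy)\le Cy^s,\qquad E\in\Sigma,\quad0<y<1,
\end{equation}
with $s>0$. Since $L=0$ on $\Sigma$, H\"older continuity of $N$ would imply \eqref{eq:Lholder} by the Thouless formula. Homogeneity would imply it as well. Indeed, $\Sigma$ would then have harmonic measure bounded below at every small scale around $E$. The maximum of the subharmonic function $L$ on a disc centered at $E$ would therefore decrease by a fixed factor each time the radius is halved. \qed

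\end{document}
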